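# A short proof of the diffusivity bounds for 1D Brownian polymers, with the conjectured lower exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tarrès, Tóth and Valkó proved that the mean square displacement of the stationary one-dimensional self-repelling Brownian polymer lies between $t^{5/4}$ and $t^{3/2}$, the lower bound in the sense of Laplace transforms. Their proof uses the resolvent method on Fock space. We give a short proof of their theorem, for all infrared exponents, by elementary stochastic calculus. The lower bound comes from taking the expectation of one Itô formula. The proof also shows that the bound $t^{5/4}$ holds at every large time, and that the time-averaged and Laplace lower bounds hold with the conjectured exponent $4/3$.

## 1. Introduction

### The model

Let $\hat b\ge0$ be an even function with $\int|p|^k\hat b(p)\,dp<\infty$ for all $k\ge0$. Put
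$$\sigma(dp)=\frac{\hat b(p)}{2\pi}\,dp,\qquad b(x)=\int e^{ipx}\,\sigma(dp).$$
This includes every smooth integrable $b$ of positive type, which is the class treated in [TTV]. We do not need $b$ to be integrable.

Let $\xi$ be a centred Gaussian field with covariance $b(x-y)$. Its law $\mu$ lives on the space $\Omega$ of smooth functions which, together with all their derivatives, grow more slowly than any positive power of $|x|$. Write $\tau_z\omega=\omega(z+\cdot)$.

Let $B$ be a standard Brownian motion independent of $\xi$. The Brownian polymer $X$ [NRW, DR], its drift profile $\zeta$, and the profile $\eta$ seen from the particle are defined by
$$\zeta_t(x)=\xi(x)-\int_0^t b'(x-X_s)\,ds,\qquad \eta_t=\tau_{X_t}\zeta_t,\qquad X_t=B_t+\int_0^t\eta_s(0)\,ds. \tag{1}$$
The drift is locally Lipschitz with at most linear growth, so (1) has a unique solution for every $\xi\in\Omega$ and every continuous path $B$. The pair $(X_{t+\cdot}-X_t,\eta_{t+\cdot})$ solves (1) with data $(\eta_t,B_{t+\cdot}-B_t)$. Hence $\eta$ is a Markov process.

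We study
$$E(t)=\mathbf E X_t^2,\qquad A(t)=\frac1t\int_0^tE(s)\,ds,\qquad \hat E(\lambda)=\int_0^\infty e^{-\lambda t}E(t)\,dt .$$
The *infrared condition* with exponent $\alpha\in(-1,1)$ is
$$C_1:=\limsup_{p\to0}|p|^{-\alpha}\hat b(p)<\infty,\qquad C_2:=\liminf_{p\to0}|p|^{-\alpha}\hat b(p)>0. \tag{IR}$$
The locally self-repelling case is $\alpha=0$.

### Previous results

The main theorem of Tarrès, Tóth and Valkó [TTV, Theorem 3] states that, under (IR),
$$\limsup_{\lambda\to0}\lambda^{(5-\alpha)/2}\hat E(\lambda)\le C_3<\infty,\qquad \liminf_{\lambda\to0}\lambda^{(9-2\alpha+\alpha^2)/4}\hat E(\lambda)\ge C_4>0, \tag{2}$$
where $C_3,C_4$ depend only on $\alpha,C_1,C_2$. They convert the upper bound, but not the lower bound, into a bound on $E(t)$, and they conjecture that $E(t)\asymp t^{4/(3+\alpha)}$.

Without (IR), they also prove that $\mu$ is invariant and ergodic for $\eta$ (their Theorem 1), and that the limit points of $E(t)/t$ lie between $1$ and $1+\int p^{-2}\hat b(p)\,dp$ (their Theorem 2).

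Giles and Gräfner [GG] extended (2) to singular interactions by the same techniques, and describe these bounds as the best known in one dimension. I know of no other proof of (2) and no improvement of it. The scaling $X_t\approx t^{2/3}$ is known for certain lattice models [T, KMMP], through Ray–Knight theorems that are not available for (1).

### What is new

**Theorem 1.** *Assume* (IR). *There are $c,C\in(0,\infty)$, depending only on $\alpha,C_1,C_2$, such that for all large $t$ and all small $\lambda>0$,*
$$c\,t^{(5-2\alpha+\alpha^2)/4}\le E(t)\le C\,t^{(3-\alpha)/2}, \tag{3}$$
$$A(t)\ge c\,t^{4/(3+\alpha)}, \tag{4}$$
$$c\,\lambda^{-1-4/(3+\alpha)}\le \hat E(\lambda)\le C\,\lambda^{-(5-\alpha)/2}. \tag{5}$$

The bounds (5) contain (2) and strictly improve its lower half, because
$$1+\frac4{3+\alpha}-\frac{9-2\alpha+\alpha^2}{4}=\frac{(1+\alpha)^2(1-\alpha)}{4(3+\alpha)}>0 .$$
The lower bounds in (3), (4) and (5) are all new. The conjectured upper bound is not proved here.

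Theorem 1 follows quickly from the next result, which does not assume (IR).

**Theorem 2.**

(a) *For all $t,\varepsilon>0$,*
$$t\le E(t)\le t+\big(2\sqrt t+\varepsilon t\big)^2\int\frac{\sigma(dp)}{p^2+\varepsilon^2}.$$

(b) *For all $t>0$,*
$$E(t)\ge\frac{t^2}{256}\;\sigma\Big\{p:\ |p|\le\tfrac12A(t)^{-1/2}\Big\}.$$

(c) *The measure $\mu$ is invariant and ergodic for $\eta$, and $X_t/t\to0$ almost surely.*

Part (c) is Theorem 1 of [TTV] with its corollary. Letting $\varepsilon\to0$ in (a) gives $1\le E(t)/t\le1+\frac2\pi\int p^{-2}\hat b(p)\,dp$. This gives their Theorem 2, read with the Fourier normalisation fixed above.

### Method and credit

The proof in [TTV] writes the generator of $\eta$ and its adjoint in terms of creation and annihilation operators. It then applies a variational formula for the resolvent and estimates integrals over the second Wiener chaos. The proof below uses no generator, chaos decomposition, resolvent or Tauberian lemma, and it takes no result from [TTV]. Besides Itô calculus, the bounds need two textbook facts.

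* **Girsanov's theorem** [KS, Theorem 3.5.1 and Corollary 3.5.16]. Let $a_s(X)$ be progressively measurable, with $|a_s|\le K(1+\max_{r\le s}|X_r|)$ on $[0,T]$. Then $\exp(\int_0^Ta\,dX-\frac12\int_0^Ta^2ds)$ is a probability density with respect to Wiener measure $W$. Under the weighted measure, $X-\int_0^\cdot a\,ds$ is a Brownian motion.
* **Gaussian tilting.** Let $N$ be centred and jointly Gaussian with $\xi$. After weighting by $\exp(N-\frac12\operatorname{Var}N)$, the field $\xi$ is Gaussian with the same covariance and with mean $\operatorname{Cov}(\xi(\cdot),N)$.

The symmetry in Lemma 3 and the orthogonality (10) were found in [TTV] from the generator. We prove the symmetry by writing a Girsanov density in time-symmetric form, as is classical for gradient diffusions. Lemma 4 is the forward–backward martingale argument of Lyons and Zheng [LZ], in the covariation form of [FPS]. The main new ingredient is the identity (11). It turns a self-consistent scaling argument, of the kind described heuristically in [TV, Appendix], into a rigorous inequality.

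## 2. Itô's formula and time reversal

Let $u$ be a finite signed measure on $\mathbb R$ with a finite first absolute moment, and put
$$\Phi^u_t=\int_0^{X_t}(u*\xi)(x)\,dx-\int_0^t(u*b)(X_t-X_s)\,ds .$$
This is an antiderivative of $u*\zeta_t$, evaluated at $X_t$. Up to sign, it is a smoothed analogue of the height process of [TW]. Itô's formula gives
$$\Phi^u_t=\int_0^t(u*\eta_s)(0)\,dX_s+\frac12\int_0^t(u*\eta_s')(0)\,ds-t\,(u*b)(0). \tag{6}$$
For the second term of $\Phi^u$, apply the usual formula to $t\mapsto(u*b)(X_t-X_s)$ for $t\ge s$, and integrate over $s$. Stochastic Fubini applies because $u*b$ has bounded derivatives. Formula (6) also holds when $X$ is a Brownian motion independent of $\xi$, with $\zeta$ and $\eta$ defined from $(\xi,X)$ as in (1).

The same computation, applied to $(u*\eta_t)(0)=(u*\xi)(X_t)-\int_0^t(u*b')(X_t-X_s)\,ds$, gives
$$d\,(u*\eta_t)(0)=(u*\eta_t')(0)\,dB_t+\text{a continuous finite variation term}. \tag{7}$$

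Now fix $T>0$. Through (1), regard $\zeta,\eta,B$ on $[0,T]$ as functions of the pair $(\xi,X)$. Define the *reversed pair* by
$$\tilde\xi=-\eta_T,\qquad \tilde X_s=X_{T-s}-X_T\quad(0\le s\le T).$$
A tilde on any other quantity means that it is evaluated at the reversed pair. Substitution in (1) gives
$$\tilde\zeta_s=-\tau_{X_T}\zeta_{T-s},\qquad \tilde\eta_s=-\eta_{T-s},\qquad \tilde B_s=B_{T-s}-B_T. \tag{8}$$

**Lemma 3.** *Reversal preserves the law $\mathbf P$ of $(\xi,(X_s)_{s\le T})$.*

*Proof.* We find a reversal-invariant measure $\mathbf Q$ such that $d\mathbf P/d\mathbf Q$ is also invariant.

*The measure.* Under $\mu\otimes W$, and given $X$, the variable $L=\int_0^T\xi'(X_s)\,ds$ is centred Gaussian. Its variance $v$ and its covariance with the field are
$$v=-\int_0^T\!\!\int_0^Tb''(X_s-X_r)\,dr\,ds,\qquad \operatorname{Cov}(\xi(x),L)=-\int_0^Tb'(x-X_s)\,ds=\zeta_T(x)-\xi(x).$$
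Let $\mathbf Q=e^{-L/2-v/8}\,(\mu\otimes W)$ and $\chi=\frac12(\xi+\zeta_T)$. By Gaussian tilting with $N=-L/2$, the pair $(\chi,X)$ has law $\mu\otimes W$ under $\mathbf Q$.

By (8), $\tilde\chi=-\tau_{X_T}\chi$. Translations and the sign change preserve $\mu$, and $X\mapsto\tilde X$ preserves $W$. So $(\tilde\chi,\tilde X)$ also has law $\mu\otimes W$ under $\mathbf Q$. Since $(\chi,X)$ determines $(\xi,X)$, reversal preserves $\mathbf Q$.

*The density.* For fixed $\xi$ we have $|\eta_s(0)|\le|\xi(X_s)|+T\|b'\|_\infty$. Girsanov's theorem and uniqueness for (1) therefore give
$$\frac{d\mathbf P}{d(\mu\otimes W)}=\exp\Big(\int_0^T\eta_s(0)\,dX_s-\frac12\int_0^T\eta_s(0)^2ds\Big).$$
By (1), $\int_0^T\eta_s'(0)\,ds=L+v/2$. So (6) with $u=\delta_0$ shows that the stochastic integral equals $\Phi+Tb(0)-L/2-v/4$, where $\Phi=\Phi_T^{\delta_0}$. Hence
$$\frac{d\mathbf P}{d\mathbf Q}=\exp\Big(\Phi+Tb(0)-\frac v8-\frac12\int_0^T\eta_s(0)^2ds\Big).$$
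Reversal leaves $v$ unchanged, and by (8) it leaves the last integral unchanged. Finally, integrating the formula for $\zeta_T$ over $[0,X_T]$ gives
$$\tilde\Phi=\int_0^{X_T}\zeta_T(x)\,dx-\int_0^Tb(X_s)\,ds=\int_0^{X_T}\xi(x)\,dx-\int_0^Tb(X_T-X_s)\,ds=\Phi .\qquad\square$$

In particular, $\eta_T=-\tilde\xi$ has law $\mu$ for every $T$. Thus **$\eta$ is stationary and $X$ has stationary increments.**

## 3. The upper bound

For a function $g$ on $\Omega$, write $\nabla g(\omega)=\frac{d}{dz}g(\tau_z\omega)\big|_{z=0}$.

**Lemma 4.** *Let $g(\omega)=(u*\omega)(0)$ or $g(\omega)=e^{i(u*\omega)(0)}$, with $u$ as in Section 2. Then*
$$\Big\|\int_0^T\nabla g(\eta_s)\,ds\Big\|_{L^2(\mathbf P)}\le2\sqrt T\,\|g\|_{L^2(\mu)}. \tag{9}$$

*Proof.* By (7), the integral is the quadratic covariation of $g(\eta)$ and $B$ on $[0,T]$. With $s_j=jT/n$, it is therefore the limit in probability of
$$\sum_{j=0}^{n-1}g(\eta_{s_{j+1}})(B_{s_{j+1}}-B_{s_j})-\sum_{j=0}^{n-1}g(\eta_{s_j})(B_{s_{j+1}}-B_{s_j}).$$
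The terms of the second sum are orthogonal, so by stationarity its $L^2$ norm is $\sqrt T\,\|g\|_{L^2(\mu)}$. By (8), the first sum equals $-\sum_jg(-\tilde\eta_{s_j})(\tilde B_{s_{j+1}}-\tilde B_{s_j})$. By Lemma 3 and the symmetry of $\mu$, it has the same norm. Fatou's lemma gives (9). $\square$

**Proof of Theorem 2(a).** For $s\le t$, Lemma 3 with $T=s$ gives
$$\mathbf E[B_t\,\eta_s(0)]=\mathbf E[B_s\,\eta_s(0)]=\mathbf E[\tilde B_s\,\tilde\xi(0)]=\mathbf E[B_s\,\xi(0)]=0 .$$
Therefore
$$E(t)=t+\mathbf E\Big(\int_0^t\eta_s(0)\,ds\Big)^2. \tag{10}$$
Take $g(\omega)=\int_0^\infty e^{-\varepsilon x}\omega(-x)\,dx$. Integration by parts and the spectral representation of $b$ give
$$\omega(0)=\nabla g(\omega)+\varepsilon g(\omega),\qquad \|g\|_{L^2(\mu)}^2=\int\frac{\sigma(dp)}{p^2+\varepsilon^2}.$$
By (9) and stationarity, the integral in (10) has $L^2$ norm at most $(2\sqrt t+\varepsilon t)\|g\|_{L^2(\mu)}$. $\square$

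## 4. The lower bound

Write $U=u*\xi$ and $h=u*b$. Insert $dX_s=dB_s+\eta_s(0)\,ds$ into (6) and take expectations. Since $\eta_s$ has law $\mu$, the $dB$ integral is a square-integrable martingale, and
$$\mathbf E[(u*\eta_s)(0)\,\eta_s(0)]=h(0),\qquad \mathbf E[(u*\eta_s')(0)]=0 .$$
Thus $\mathbf E\Phi_t^u=0$, that is,
$$\boxed{\ \mathbf E\int_0^{X_t}U(x)\,dx=\int_0^t\mathbf E\,h(X_t-X_s)\,ds.\ } \tag{11}$$
If the polymer moved too little, the left side would be small while the right side would be close to $t\,h(0)$. We quantify this by taking $u$ to be a low-pass filter.

**Proof of Theorem 2(b).** By (a), $0<A(t)<\infty$. Put $\varepsilon=A(t)^{-1/2}$. Choose an even Schwartz function $u$ whose transform $\hat u(p)=\int e^{-ipx}u(x)\,dx$ satisfies
$$\mathbf 1_{\{|p|\le\varepsilon/2\}}\le\hat u(p)\le\mathbf 1_{\{|p|\le\varepsilon\}}.$$
Let $m=\int\hat u\,d\sigma$. Then $m\ge\sigma\{|p|\le\varepsilon/2\}$, and for every $x$,
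$$h(x)=\int\cos(px)\,\hat u(p)\,\sigma(dp)\ge m\Big(1-\frac{\varepsilon^2x^2}2\Big),\qquad \mathbf E\,U(x)^2=\int\hat u^2\,d\sigma\le m .$$

Since $\mathbf E(X_t-X_s)^2=E(t-s)$, the right side of (11) is at least
$$mt\Big(1-\frac{\varepsilon^2A(t)}2\Big)=\frac{mt}2 .$$

Since $U(x)$ is centred Gaussian, $\mathbf E\,U(x)^4\le3m^2$. By the inequalities of Hölder and Chebyshev, which need no independence between $U$ and $X_t$, the left side of (11) is at most
$$\int_{\mathbb R}\mathbf E\big[|U(x)|\,\mathbf 1_{\{|X_t|\ge|x|\}}\big]dx\le(3m^2)^{1/4}\int_{\mathbb R}\min\Big(1,\frac{E(t)}{x^2}\Big)^{3/4}dx=6\cdot3^{1/4}\sqrt{mE(t)} .$$

As $6\cdot3^{1/4}<8$, we obtain $mt/2\le8\sqrt{mE(t)}$. Hence $E(t)\ge mt^2/256$. $\square$

## 5. Proof of Theorem 1

The constants $c,C$ may change from line to line, but depend only on $\alpha,C_1,C_2$. Choose $\delta>0$ such that $\frac12C_2|p|^\alpha\le\hat b(p)\le2C_1|p|^\alpha$ for $0<|p|\le\delta$.

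*Upper bounds.* Theorem 2(a) with $\varepsilon=t^{-1/2}$ gives, for all $t>0$,
$$E(t)\le t+9t\Big(\frac{C_1}{\pi}\int_{\mathbb R}\frac{|p|^\alpha\,dp}{p^2+1/t}+\frac{b(0)}{\delta^2}\Big)=C\,t^{(3-\alpha)/2}+\Big(1+\frac{9b(0)}{\delta^2}\Big)t .$$
The linear term is of lower order because $\alpha<1$. This proves the upper bound in (3). Integrating gives the upper bound in (5), and also $A(t)\le Ct^{(3-\alpha)/2}$ for large $t$.

*Lower bounds.* Since $A(t)\ge t/2\to\infty$, Theorem 2(b) gives, for large $t$,
$$E(t)\ge c\,t^2A(t)^{-(1+\alpha)/2}. \tag{12}$$
Inserting the upper bound on $A(t)$ proves the lower bound in (3), because
$$2-\frac{(3-\alpha)(1+\alpha)}4=\frac{5-2\alpha+\alpha^2}{4}.$$

Stationarity of increments gives $E(t)\le2E(s)+2E(t-s)$. Averaging over $s\in[0,t]$ gives $E(t)\le4A(t)$. So (12) implies $A(t)^{(3+\alpha)/2}\ge ct^2$, which is (4). Finally,
$$\hat E(\lambda)\ge e^{-1}\int_0^{1/\lambda}E(t)\,dt=\frac{A(1/\lambda)}{e\lambda},$$
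which gives the lower bound in (5). $\square$

**Remark.** By (12), the conjectured upper bound $E(t)=O(t^{4/(3+\alpha)})$ would imply the matching lower bound at every large time. So the conjecture of [TTV] is reduced to its upper half.

## 6. Ergodicity

This section is not needed for Theorem 1.

**Proof of Theorem 2(c).** Invariance was proved in Section 2. Let $f$ be bounded and measurable, with $f(\eta_s)=f(\xi)$ almost surely for each $s$. Since $\eta$ is a stationary Markov process, ergodicity follows if every such $f$ is $\mu$-a.s. constant.

Let $g(\omega)=\exp(i\sum_{j=1}^nc_j\omega(x_j))$, with real $c_j,x_j$. By stationarity and Lemma 4,
$$T\int f\,\nabla g\,d\mu=\mathbf E\Big[f(\xi)\int_0^T\nabla g(\eta_s)\,ds\Big]=O(\sqrt T).$$
Letting $T\to\infty$ gives $\int f\,\nabla g\,d\mu=0$. Each $g\circ\tau_z$ has the same form as $g$, so $\int f\,(g\circ\tau_z)\,d\mu$ does not depend on $z$.

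By the Riemann–Lebesgue lemma, $b(z)\to0$ as $z\to\infty$. A stationary Gaussian field whose covariance tends to zero is mixing. Letting $z\to\infty$ therefore gives $\int fg\,d\mu=\int f\,d\mu\int g\,d\mu$. The functions $g$ span a dense subspace of $L^2(\mu)$, so $f$ is constant.

The ergodic theorem, applied to (1), now gives $X_t/t\to\mathbf E\,\xi(0)=0$ almost surely. $\square$
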